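\documentclass[a4paper,reqno,11pt]{amsart}

\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}

\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{example}[thm]{Example}

\numberwithin{equation}{section}

\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\length}{\operatorname{length}}

\begin{document}

\title[Uniform log canonical thresholds]{Uniform log canonical thresholds on minimal models and on varieties of Calabi--Yau type}
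\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $(X,B+M)$ be a projective $\epsilon$-lc generalized pair such that $N=K_X+B+M$ is nef. We bound from below the log canonical thresholds of all effective divisors numerically equivalent to $B+M$, in terms of $\dim X$, $\epsilon$, and the corresponding thresholds of $N$. Nothing is assumed about degrees, volumes, coefficients, or rational connectedness. The case $N\equiv 0$ proves in every dimension a conjecture of Chen, Di Cerbo, Han, Jiang, and Svaldi: there is $t=t(d,\epsilon)>0$ such that $(X,(1+t)B)$ is klt for every $\epsilon$-klt log Calabi--Yau pair $(X,B)$ of dimension $d$. The main tool is a height inequality for families of log Calabi--Yau pairs over curves.
\end{abstract}

\keywords{Log canonical thresholds, Calabi--Yau pairs, minimal models}
\subjclass[2020]{14E30, 14J32, 14J45}
\maketitle

\section{Introduction}
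The ground field is $\mathbb{C}$ unless another one is specified.

Birkar's proof of the BAB Conjecture rests on a uniform lower bound for log canonical thresholds of linear systems on $\epsilon$-lc pairs \cite{Bir21}. This bound needs a very ample divisor of bounded degree. Such a divisor exists on $\epsilon$-lc Fano varieties, and in this way Birkar also proved Ambro's conjecture on their $\alpha$-invariants. Log Calabi--Yau pairs, and minimal models in general, do not form bounded families, and no such divisor is available on them.

Chen, Di Cerbo, Han, Jiang, and Svaldi met this difficulty in their proof that rationally connected Calabi--Yau $3$-folds are birationally bounded \cite{CDHJS}. They obtained the bound that they needed for del Pezzo surfaces and for certain conic bundle surfaces, and predicted that it holds in general.

\begin{conj}[{\cite[Conjecture 3.7]{CDHJS}, cf. \cite[Conjecture 1.13]{Jiang}}]\label{conj}
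Given a positive integer $d$ and $\epsilon>0$, there is $t>0$ such that $(X,(1+t)B)$ is klt whenever $(X,B)$ is a projective $\epsilon$-klt pair of dimension $d$ with $K_X+B\equiv 0$.
\end{conj}

Here $K_X$ has to be $\bQ$-Cartier for the conclusion to make sense. If $B$ is big, the conjecture follows from \cite{Bir21}. If $X$ is rationally connected, then $X$ is bounded in codimension one \cite{BDCS,Bir23}. This does not settle the question, because the singularities of $(X,(1+t)B)$ change under flops. Actual boundedness has recently been obtained in \cite{RC} for rationally connected pairs of fixed index, under a standing assumption made there. Conjecture \ref{conj} allows arbitrary coefficients and arbitrary $X$.

We deduce the conjecture from an inequality that holds on all $\epsilon$-lc minimal models. For a pseudo-effective $\bR$-Cartier divisor $D$ on $X$ and a prime divisor $E$ on a resolution $\pi\colon Y\to X$, put
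\[
\tau_E(D)=\max\{x\geq 0\mid \pi^*D-xE \text{ is pseudo-effective}\}.
\]
This number bounds the multiplicity along $E$ of every effective divisor numerically equivalent to $D$. We write $a(E,X,B+M)$ for the log discrepancy of $E$ with respect to a generalized pair; ordinary pairs are the case $M=0$.

\begin{thm}\label{main}
Fix a positive integer $d$ and a real number $\epsilon>0$. There is a number $c=c(d,\epsilon)$ with the following property. Assume that
\begin{enumerate}
\item $(X,B+M)$ is a projective $\epsilon$-lc generalized pair of dimension $d$,
\item $K_X$ is $\bQ$-Cartier, and
\item $N=K_X+B+M$ is nef.
\end{enumerate}
Then every prime divisor $E$ over $X$ satisfies
\[
\tau_E(B+M)\leq c\,\bigl(a(E,X,B+M)+\tau_E(N)\bigr).
\]
\end{thm}

Put $\alpha(D)=\inf_E a(E,X,B+M)/\tau_E(D)$. For big $D$ this is the log canonical threshold of the $\bR$-linear system of $D$. Theorem \ref{main} gives
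\[
\frac{1}{\alpha(B+M)}\leq c\left(1+\frac{1}{\alpha(K_X+B+M)}\right).
\]
Thus, in every Kodaira dimension, the boundary of an $\epsilon$-lc minimal model can be very singular only if its log canonical class is. The term $\tau_E(N)$ is necessary, and there is no local version of the inequality, see Example \ref{example}.

Taking $M=-(K_X+B)$, we obtain Conjecture \ref{conj} in a stronger form. It also removes the bigness assumption from Birkar's bound on $\alpha$-invariants.

\begin{cor}\label{cor.cy}
Fix a positive integer $d$ and a real number $\epsilon>0$. There is $t=t(d,\epsilon)>0$ with the following property. Let $(X,B)$ be a projective $\epsilon$-lc pair of dimension $d$ such that $K_X$ is $\bQ$-Cartier and $-(K_X+B)$ is nef. Then $(X,B+t\Gamma)$ is $\frac{\epsilon}{2}$-lc for every effective $\bR$-Cartier divisor $\Gamma$ such that $-K_X-\Gamma$ is pseudo-effective. In particular $(X,(1+t)B)$ is $\frac{\epsilon}{2}$-lc, and Conjecture \ref{conj} holds.
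\end{cor}

As a consequence, the extremal rays on which $K_X$ is \emph{positive} have bounded length. This extends the effective ampleness result \cite[Lemma 3.8]{CDHJS}, which motivated the conjecture, to all dimensions and all bases (Corollary \ref{cor.rays}).

The new ingredient in the proof is Theorem \ref{height}. It concerns a family of $\epsilon$-lc log Calabi--Yau pairs over a curve whose generic fiber is Fano. Roughly speaking, it says that the components of small log discrepancy in the degenerate fibers are close to each other, the total distance being at most a fixed multiple of the degree of the moduli part. As the coefficients are arbitrary, the fibers lie in no fixed moduli space of pairs, and we argue with vector bundles of pluri-anticanonical sections instead.

We rely on Birkar's theorems on Fano varieties and Fano fibrations \cite{Bir21,Bir23}. The idea of exchanging a small part of the boundary for another anticanonical divisor, and then applying the canonical bundle formula, is taken from \cite{DCS} and \cite[Theorem 4.5]{CDHJS}. Our way of comparing components of a fiber is modeled on the weight functions of \cite{MN} and on the graded norms of \cite{BJ}.

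Theorem \ref{main} is empty when $B+M\equiv 0$. So it does not bear on the boundedness of Calabi--Yau manifolds. Nor does it settle the conjectures on minimal log discrepancies discussed in \cite[Section 5]{CDHJS}.

\section{Preliminaries}
For basic notions of the minimal model program we refer to \cite{KM}.

\subsection{Generalized pairs}
A \emph{generalized pair} $(X,B+M)$ \cite{BZ} consists of a normal projective variety $X$, an effective $\bR$-divisor $B$, and a nef $\bR$-divisor $M_Y$ on a resolution $\pi\colon Y\to X$, such that $K_X+B+M$ is $\bR$-Cartier, where $M=\pi_*M_Y$. We freely replace $Y$ by a higher model and $M_Y$ by its pull-back. The pair is \emph{rational} if $B$ and $M_Y$ are $\bQ$-divisors. Write
\[
K_Y+B_Y+M_Y=\pi^*(K_X+B+M),
\]
and put $a(E,X,B+M)=1-\mult_EB_Y$. The pair is \emph{$\epsilon$-lc} (resp. \emph{klt}) if this number is at least $\epsilon$ (resp. positive) for every prime divisor $E$ on or over $X$.

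Suppose that $K_X$ is $\bQ$-Cartier, and write $a(E,X)=a(E,X,0)$. By the Negativity Lemma,
\begin{equation}\label{eq.neg}
\pi^*(B+M)-M_Y=\sum_{E\subset Y}\bigl(a(E,X)-a(E,X,B+M)\bigr)E\geq 0.
\end{equation}
In particular $B+M$ is pseudo-effective. Moreover, if $(X,B+M)$ is $\epsilon$-lc, then so is $(X,s(B+M))$ for $0\leq s\leq 1$.

\subsection{Pseudo-effective thresholds}
Let $f\colon X\to Z$ be a contraction. A prime divisor $E$ over $X$ is \emph{horizontal} if its center dominates $Z$. Otherwise $\ord_E$ restricts to $m\ord_P$ on the function field of $Z$, for a prime divisor $P$ over $Z$ and an integer $m>0$. We then say that $E$ \emph{lies over $P$ with multiplicity $m$}.

The number $\tau_E(D)$ does not depend on the resolution, and it is homogeneous in $D$. The following properties are immediate from the definition, the closedness of the pseudo-effective cone, and \eqref{eq.neg}.

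\begin{lem}\label{lem.tau}
Let $D$ be a pseudo-effective $\bR$-Cartier divisor.
\begin{enumerate}
\item If $\pi^*D\equiv D'+D''+G$ on a resolution containing $E$, with $D',D''$ pseudo-effective and $G\geq 0$, then $\tau_E(D)\geq\tau_E(D')+\mult_EG$.
\item If pseudo-effective classes $D_k$ tend to $D$, then $\limsup\tau_E(D_k)\leq\tau_E(D)$.
\item If $D$ is a divisor on $Z$, and $E$ lies over $P$ with multiplicity $m$, then $m\tau_P(D)\leq\tau_E(f^*D)$.
\item If $(X,B+M)$ is a generalized pair and $K_X$ is $\bQ$-Cartier, then
\[
0\leq a(E,X)-a(E,X,B+M)\leq\tau_E(B+M).
\]
\end{enumerate}
\end{lem}

The next lemma produces curves that detect $\tau_P$ and meet $P$ only at general points.

\begin{lem}\label{lem.curves}
Let $Z$ be a smooth projective variety of dimension $n\geq 1$, $P$ a prime divisor, and $H$ an ample $\bQ$-divisor on $Z$. There exist a resolution $Z'\to Z$ and a base point free linear system on $Z'$ defining a birational morphism, such that the intersection $\gamma$ of $n-1$ general members satisfies
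\[
0<H\cdot\gamma\leq 2\,n!\,\tau_P(H)\,(P'\cdot\gamma).
\]
Here $P'$ is the strict transform of $P$, and $H$ also denotes its pull-back.
\end{lem}

\begin{proof}
If $n=1$, take $\gamma=Z$. Let $n\geq 2$. We may assume that $H$ is very ample. Put $\tau=\tau_P(H)>0$. A nonzero section of $kH$ vanishes along $P$ to order at most $k\tau$. Hence, for some $j\geq 0$, the restriction of $H^0(Z,kH-jP)$ to $P$ has dimension at least $r_k=h^0(Z,kH)/(k\tau+1)$.

Let $Z'\to Z$ resolve $|kH-jP|$, and let $A$ be the movable part. The system $|A+H|$ is free, it is birational on $Z'$ and on $P'$, and its sections restrict to a space of dimension at least $r_k$ on $P'$. The degree of a nondegenerate projective variety exceeds its codimension, so
\[
P'\cdot(A+H)^{n-1}\geq r_k-n=(1+o(1))\frac{k^{n-1}H^n}{n!\,\tau}.
\]
On the other hand $H$ and $A+H$ are nef and $kH-A$ is pseudo-effective, so $0<H\cdot(A+H)^{n-1}\leq(k+1)^{n-1}H^n$. It remains to take $k$ large.
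\end{proof}

\subsection{Positivity for fibrations}
We use the canonical bundle formula in the form given by Filipazzi, which extends work of Kawamata and Ambro.

\begin{thm}[{\cite[Theorem 1.4]{Fil}}]\label{cbf}
Let $(X,B+M)$ be a rational generalized pair and $f\colon X\to Z$ a contraction of normal projective varieties with $K_X+B+M\sim_\bQ f^*N_Z$. We allow $B$ to have negative coefficients along vertical divisors. Assume that the pair is klt over the generic point of $Z$. For a prime divisor $P$ over $Z$ put
\[
a_Z(P)=\min\left\{\frac{a(E,X,B+M)}{m}\;\middle|\;E\text{ lies over $P$ with multiplicity }m\right\}.
\]
For a birational model $\phi\colon Z'\to Z$, put $B_{Z'}=\sum_{P\subset Z'}(1-a_Z(P))P$ and $M_{Z'}=\phi^*N_Z-K_{Z'}-B_{Z'}$. Then there is a resolution $Z_1\to Z$ such that $M_{Z_1}$ is nef and $M_{Z'}$ is its pull-back for every $Z'$ dominating $Z_1$.
\end{thm}

If $B\geq 0$, then $B_Z\geq 0$. In this case $(Z,B_Z+M_Z)$ is a generalized pair with log discrepancies $a_Z(P)$, which we call the \emph{base pair}.

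\begin{thm}[{\cite[Theorem 4.13]{Cam}, \cite[Theorem 1.1]{Fuj}}]\label{semipos}
Let $(W,\Delta)$ be a projective klt pair with $\Delta$ a $\bQ$-divisor, and $g\colon W\to C$ a surjective morphism to a smooth curve. Then $g_*\OO_W(l(K_{W/C}+\Delta))$ is a nef vector bundle for every sufficiently divisible $l>0$.
\end{thm}

\subsection{Fano fibrations}
We need three theorems of Birkar. They hold over any algebraically closed field of characteristic zero.

\begin{thm}\label{birkar}
Fix positive integers $d,r$ and a real number $\epsilon>0$.
\begin{enumerate}
\item \textup{\cite[Theorem 1.1]{Bir21}} The $\epsilon$-lc Fano varieties of dimension $d$ are bounded.
\item \textup{\cite[Theorem 1.8]{Bir21}} There is $t_0>0$ with the following property. If $(X,\Delta)$ is a projective $\epsilon$-lc pair of dimension $d$, and $A$ is very ample with $A^d\leq r$ and $A-\Delta$ ample, then $(X,\Delta+t_0\Gamma)$ is lc for all $0\leq\Gamma\sim_\bR A$.
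\item \textup{\cite[Theorem 1.1]{Bir23}} There is $\delta>0$ with the following property. If $(X,\Delta)$ is an $\epsilon$-lc pair of dimension $d$, and $X\to Z$ is a contraction with $K_X+\Delta\sim_{\bR,Z}0$ and $-K_X$ big over $Z$, then the base pair is $\delta$-lc.
\end{enumerate}
\end{thm}

\begin{definition}
An \emph{$\epsilon$-lc Fano fibration} $f\colon(X,B+M)\to Z$ consists of a rational $\epsilon$-lc generalized pair and a contraction of normal projective varieties with $\dim Z<\dim X$, such that $-K_X$ is $\bQ$-Cartier and ample over $Z$, and $K_X+B+M\sim_{\bQ,Z}0$.
\end{definition}

\begin{lem}\label{lem.birkar}
There are rational numbers $\delta>0$ and $0<\theta<1$, depending only on $d$ and $\epsilon$, such that the following hold for every $\epsilon$-lc Fano fibration $f\colon(X,B+M)\to Z$ with $\dim X\leq d$.
\begin{enumerate}
\item The base pair is $\delta$-lc.
\item If $Z$ is a point, then $2\theta\,\tau_E(-K_X)\leq a(E,X,B+M)$ for every $E$. Consequently $(X,(1+\theta)(B+M))$ is klt, and so is $(X,(1-\theta)(B+M)+\theta\Gamma)$ for every $0\leq\Gamma\sim_\bQ-K_X$.
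\end{enumerate}
\end{lem}

\begin{proof}
Choose an ample divisor $A$ on $Z$ such that $B+M+f^*A$ is ample, and let $0<\eta<1$ be rational. The generalized pair $(X,(1-\eta)(B+M))$ is $\epsilon$-lc. The divisor
\[
(1-\eta)M_Y+\eta\,\pi^*(B+M+f^*A)
\]
is nef and big. So it is $\bQ$-linearly equivalent to the sum of a general ample $\bQ$-divisor and an arbitrarily small multiple of a fixed effective divisor. Adding the push-forward of this sum to $(1-\eta)B$, we obtain an $\frac{\epsilon}{2}$-lc pair $(X,\Delta)$ with $K_X+\Delta\sim_{\bQ,Z}0$ and
\[
a(E,X,\Delta)\leq(1-\eta)\,a(E,X,B+M)+\eta\,a(E,X)
\]
for all $E$.

By Theorem \ref{birkar}(3), $a(E,X,\Delta)\geq m\delta$ whenever $E$ has multiplicity $m$ over a divisor over $Z$. Letting $\eta\to 0$ gives (1).

If $Z$ is a point, then $X$ is an $\epsilon$-lc Fano variety. By Theorem \ref{birkar}(1), $-rK_X$ is very ample of bounded degree for some bounded $r\geq 2$. Theorem \ref{birkar}(2) gives $rt_0\,\tau_E(-K_X)\leq a(E,X,\Delta)$, and we let $\eta\to 0$ again. The last assertions follow from Lemma \ref{lem.tau}(4).
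\end{proof}

\section{A height inequality over curves}\label{sec.height}
In this section we prove the estimate on which the induction is based.

\subsection{Setting}\label{setting}
Let $C$ be a smooth projective curve with function field $K$. Let $F$ be a geometrically integral normal projective variety over $K$ of dimension $n\geq 1$, with $-K_F$ ample and $\bQ$-Cartier. Let $g\colon W\to C$ be a contraction from a smooth projective variety, and let $\mu\colon W_K\to F$ be a birational morphism from its generic fiber. Let $B_W$ be a $\bQ$-divisor and $M_W$ a nef $\bQ$-divisor on $W$. We assume that
\begin{enumerate}
\item all fibers $W_p$ of $g$ are reduced,
\item $K_{W/C}+B_W+M_W\sim_\bQ 0$,
\item $B_F=\mu_*(B_W|_{W_K})$ is effective, and the generalized pair $(F,B_F+M_F)$ with nef part $M_W|_{W_K}$ is $\epsilon$-lc, and
\item the horizontal components of $B_W$ and the closures of the $\mu$-exceptional divisors form a simple normal crossing divisor.
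\end{enumerate}
By (2), $B_W|_{W_K}$ is the crepant boundary of $(F,B_F+M_F)$.

For $k>0$ divisible by the Cartier index of $K_F$, put $V_k=H^0(F,-kK_F)$ and $\rho_k=\dim_KV_k$. We regard a nonzero $s\in V_k$ as a rational section of $-kK_{W/C}$, with divisor $\Div(s)$ on $W$. For a component $E$ of a fiber, write
\[
v_E(s)=\mult_E\Div(s),\qquad b_E=\mult_EB_W.
\]
The \emph{distance} between two components of the same fiber is
\[
\dist(E,E')=\sup_k\ \sup_{0\neq s\in V_k}\frac{|v_E(s)-v_{E'}(s)|}{k}.
\]
A \emph{selection} $\bE=(E_p)_{p\in C}$ is a choice of one component in every closed fiber. Its \emph{height} is
\[
h(\bE)=-\sum_{p\in C}b_{E_p}.
\]
In the notation of Theorem \ref{cbf}, this is $\deg M_C$ plus the total amount by which the log discrepancies $1-b_{E_p}$ exceed the minima $a_C(p)$.

\begin{thm}\label{height}
There is a number $c_0=c_0(n,\epsilon)$ such that, in the setting of Section \ref{setting}, any two selections satisfy
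\[
\sum_{p\in C}\dist(E_p,E'_p)\leq c_0\bigl(h(\bE)+h(\bE')\bigr).
\]
\end{thm}

Neither the genus of $C$ nor the number of singular fibers appears in this inequality. Each selection extends $V_k$ to a vector bundle on $C$. We bound the degrees of these two bundles from above, and show that they contain a common nef subsheaf of full rank. Hence they are close to each other.

Fix $\theta=\theta(n,\epsilon)$ as in Lemma \ref{lem.birkar}, which we apply to $F$ over the algebraic closure of $K$. Let $R$ be the horizontal $\bQ$-divisor on $W$ that restricts to $K_{W_K}-\mu^*K_F$.

\subsection{Bounds for sections}

\begin{lem}\label{lem.upper}
Every selection $\bE$ has $h(\bE)\geq 0$, and every nonzero $s\in V_k$ satisfies
\[
\sum_pv_{E_p}(s)\leq k\,\frac{1-\theta}{\theta}\,h(\bE).
\]
Moreover, $\sum_p|b_{E_p}-b_{E'_p}|\leq h(\bE)+h(\bE')$ for any two selections.
\end{lem}

\begin{proof}
Let $(\Theta,M')$ be either $(B_W,M_W)$ or
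\[
\Bigl((1-\theta)B_W+\frac{\theta}{k}\Div(s),\ (1-\theta)M_W\Bigr).
\]
In both cases $K_{W/C}+\Theta+M'\sim_\bQ 0$, and by Lemma \ref{lem.birkar}(2) the restriction to $W_K$ is the crepant pull-back of a klt generalized pair on $F$. Apply Theorem \ref{cbf} to the crepant transform on a normal projective model of $F$ over $C$. The two resulting divisors on $C$ have total degree zero. The moduli part is nef, so the discriminant part has degree at most zero. As $E_p$ has multiplicity one in $W_p$, the coefficient of the discriminant at $p$ is at least $\mult_{E_p}\Theta$. Thus $\sum_p\mult_{E_p}\Theta\leq 0$, which gives the first two assertions.

For the last one, let $E''_p$ be whichever of $E_p,E'_p$ has the larger coefficient in $B_W$. Then $\sum_p|b_{E_p}-b_{E'_p}|=h(\bE)+h(\bE')-2h(\bE'')$.
\end{proof}

The following Izumi-type bound is standard, cf. \cite{BFJ}. We need no uniformity in it.

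\begin{lem}\label{lem.finite}
The distance between two components of a fiber is finite.
\end{lem}

\begin{proof}
Fix an ample Cartier divisor $A$ on $W$ and a fiber $W_p$. For $0\neq s\in V_k$, the divisor $\Div(s)+kR\equiv k(R-K_{W/C})$ has effective horizontal part. Intersecting it with $E\cdot A^{n-1}$, for a component $E$ of $W_p$, gives
\[
\sum_{E'\subset W_p}\bigl(v_{E'}(s)-v_E(s)\bigr)\,E'\cdot E\cdot A^{n-1}\leq k\,(R-K_{W/C})\cdot E\cdot A^{n-1}.
\]
Let $x<x'$ be two consecutive values among the numbers $v_E(s)$, and sum over all $E$ with $v_E(s)\leq x$. The terms with $v_{E'}(s)\leq x$ cancel in pairs. The other terms are non-negative, and one of them is at least $x'-x$ because $W_p$ is connected. Hence $(x'-x)/k$ is bounded independently of $k$ and $s$.
\end{proof}

\subsection{A nef bundle of sections}
The restriction of $R-K_{W/C}$ to $W_K$ is $\mu^*(-K_F)$, which is big. Fix a point $o\in C$ and an integer $r>0$ such that $R-K_{W/C}+rW_o$ is big. Write $B_W=B_W^h+B_W^v$ for the decomposition into horizontal and vertical parts. For a rational number $\eta>0$, define numbers $\beta_E$ by
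\[
\sum_E\beta_EE=\frac{(1+\theta)B_W^v-\eta rW_o}{\theta+\eta}.
\]

\begin{lem}\label{lem.nef}
If $\eta$ is sufficiently small and $k$ is sufficiently divisible, then there is a nef vector bundle $\cE_k$ on $C$ with generic fiber $V_k$ and stalks
\[
\cE_{k,p}=\{s\in V_k\mid v_E(s)\geq k\beta_E\text{ for every component }E\text{ of }W_p\}.
\]
\end{lem}

\begin{proof}
The divisor $\Theta=(1+\theta)B_W^h+\theta R$ restricts on $W_K$ to the crepant boundary of $(F,(1+\theta)(B_F+M_F))$. This pair is klt by Lemma \ref{lem.birkar}(2). Write $\Theta=\Theta^+-\Theta^-$ as the difference of its positive and negative parts. Then $(W,\Theta^+)$ is klt by assumption (4), and $\Theta^-|_{W_K}$ is $\mu$-exceptional.

Write $R-K_{W/C}+rW_o\sim_\bQ A+G$ with $A$ ample and $G\geq 0$. For small $\eta$ the pair $(W,\Theta^++\eta G)$ is klt, and $(1+\theta)M_W+\eta A$ is ample. So there is a klt pair $(W,\Delta)$ with
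\[
\Delta\sim_\bQ\Theta^++(1+\theta)M_W+\eta(R-K_{W/C}+rW_o).
\]
Substituting $M_W\sim_\bQ-K_{W/C}-B_W$, we find
\[
\frac{K_{W/C}+\Delta}{\theta+\eta}\sim_\bQ R-K_{W/C}+\frac{\Theta^-}{\theta+\eta}-\sum_E\beta_EE.
\]
Let $\cE_k$ be the direct image of the line bundle given by $k$ times the right-hand side. It has the stated generic fiber and stalks, and it is nef by Theorem \ref{semipos}.
\end{proof}

\subsection{Proof of Theorem \ref{height}}
Fix a small $\eta$, and let $k$ be sufficiently divisible. Define $\cF_k\supset\cE_k$ by
\[
\cF_{k,p}=\{s\in V_k\mid v_{E_p}(s)\geq k\beta_{E_p}\}.
\]
It agrees with $\cE_k$ at the points with irreducible fiber, and it is a vector bundle by Lemma \ref{lem.finite}. Define $\cF'_k$ in the same way from $\bE'$.

\medskip
\textbf{Step 1}. We bound the length of $\cF_k/\cE_k$ from above.

By the definition of $\beta_E$ and the inequality $h(\bE)\geq 0$,
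\[
-\sum_p\beta_{E_p}=\frac{(1+\theta)h(\bE)+\eta r}{\theta+\eta}\leq\frac{(1+\theta)h(\bE)+\eta r}{\theta}.
\]
The line subbundle of $\cF_k$ spanned by a nonzero $s\in V_k$ has degree
\[
\sum_p\bigl(v_{E_p}(s)-k\beta_{E_p}\bigr)\leq\frac{k\,(2h(\bE)+\eta r)}{\theta},
\]
by Lemma \ref{lem.upper}. By Riemann--Roch, some line subbundle has degree at least $\deg\cF_k/\rho_k-g_C$, where $g_C$ is the genus of $C$. Since $\deg\cE_k\geq 0$, we obtain
\begin{equation}\label{eq.upper}
\length(\cF_k/\cE_k)\leq\deg\cF_k\leq\rho_k\left(\frac{k\,(2h(\bE)+\eta r)}{\theta}+g_C\right).
\end{equation}
The same holds for $\cF'_k$ and $\bE'$.

\medskip
\textbf{Step 2}. We bound the lengths from below at a point $p$ with $E_p\neq E'_p$.

For a nonzero $s\in V_l$ put
\[
u(s)=\bigl(v_{E_p}(s)-l\beta_{E_p}\bigr)-\bigl(v_{E'_p}(s)-l\beta_{E'_p}\bigr).
\]
Note that $u(ss')=u(s)+u(s')$. Let $D_p$ be the supremum of $|u(s)|/l$ over all $l$ and $s$; it is finite by Lemma \ref{lem.finite}. We claim that, for sufficiently divisible $k$,
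\begin{equation}\label{eq.lower}
\length(\cF_{k,p}/\cE_{k,p})+\length(\cF'_{k,p}/\cE_{k,p})\geq\frac{kD_p}{6}\,\rho_{k/3}.
\end{equation}
The claim is symmetric in the two selections. So we may assume that $u(s_0)\geq\frac34lD_p$ for some nonzero $s_0\in V_l$. Let $k=3jl$, and consider
\[
U=s_0^{2j}\,V_{jl}\subset V_k,
\]
a subspace of dimension $\rho_{k/3}$. Every nonzero $s\in U$ has
\[
u(s)\geq\tfrac32jlD_p-jlD_p=\tfrac16kD_p.
\]
If moreover $s\in\cE_{k,p}$, then $v_{E'_p}(s)\geq k\beta_{E'_p}$, and so $v_{E_p}(s)\geq k\beta_{E_p}+kD_p/6$. Since $E_p$ has multiplicity one, this means that
\[
U\cap\cE_{k,p}\subset\mathfrak{m}_p^{\lceil kD_p/6\rceil}\,(U\cap\cF_{k,p}).
\]
The $\OO_{C,p}$-module $U\cap\cF_{k,p}$ is free of rank $\rho_{k/3}$, and its quotient by $U\cap\cE_{k,p}$ embeds in $\cF_{k,p}/\cE_{k,p}$. This proves \eqref{eq.lower}.

\medskip
\textbf{Step 3}. We compare the two bounds.

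Sum \eqref{eq.lower} over the finitely many $p$ with $E_p\neq E'_p$, apply \eqref{eq.upper}, and let $k\to\infty$. As $\rho_k/\rho_{k/3}\to 3^n$, we get
\[
\sum_pD_p\leq\frac{12\cdot 3^n}{\theta}\bigl(h(\bE)+h(\bE')+\eta r\bigr).
\]
Finally,
\[
\dist(E_p,E'_p)\leq D_p+|\beta_{E_p}-\beta_{E'_p}|\leq D_p+\frac{2}{\theta}\,|b_{E_p}-b_{E'_p}|.
\]
We sum over $p$, use the last assertion of Lemma \ref{lem.upper}, and let $\eta\to 0$. The theorem follows with $c_0=(12\cdot 3^n+2)/\theta$. \qed

\section{Thresholds on minimal models}\label{sec.main}
This section is devoted to Theorem \ref{main}.

\subsection{Sketch of the proof}
We argue by induction on the dimension. A minimal model program reduces the inequality to the case of a Fano fibration.

\begin{prop}\label{prop.mmp}
Let $(X,B+M)$ be a $\bQ$-factorial rational $\epsilon$-lc generalized pair. Assume that $N=K_X+B+M$ is ample and that $K_X+N$ is not pseudo-effective. Then there are a birational map $X\dashrightarrow X'$ and an $\epsilon$-lc Fano fibration $(X',B'+M')\to Z$, with $Z$ $\bQ$-factorial and $N'=K_{X'}+B'+M'$ nef, such that every prime divisor $E$ over $X$ satisfies
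\begin{align*}
\tau_E(B+M)&\leq 2\,\tau_E(B'+M'),\\
a(E,X',B'+M')+\tau_E(N')&\leq a(E,X,B+M)+\tau_E(N).
\end{align*}
\end{prop}

On a Fano fibration, the thresholds of the total space are controlled by those of the base. This is where Theorem \ref{height} is used.

\begin{prop}\label{prop.fib}
There is a number $c_1=c_1(d,\epsilon)$ with the following property. Let $f\colon(X,B+M)\to Z$ be an $\epsilon$-lc Fano fibration with $\dim X=d$ and $Z$ $\bQ$-factorial, and let $E$ be a prime divisor over $X$.
\begin{enumerate}
\item If $E$ is horizontal, then $\tau_E(B+M)\leq c_1\,a(E,X,B+M)$.
\item If $E$ lies over $P$ with multiplicity $m$, then
\[
\tau_E(B+M)\leq c_1\bigl(a(E,X,B+M)+m\,\tau_P(B_Z+M_Z)\bigr).
\]
\end{enumerate}
\end{prop}

\subsection{Proof of Proposition \ref{prop.mmp}}
Put $L=B+M=N-K_X$. The variety $X$ is klt and $K_X$ is not pseudo-effective. By \cite[Corollary 1.3.3]{BCHM} and its proof, a $K_X$-MMP with scaling of a multiple of $N$ ends with a Mori fiber space $X'\to Z$. The variety $Z$ is $\bQ$-factorial by \cite[Proposition 3.36]{KM}.

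Let $\lambda\in\bQ$ be the last scaling coefficient of $N$. Then the transform of $K_X+\lambda N$ on $X'$ is nef and $\bQ$-linearly trivial over $Z$, and each step of the MMP is $(K_X+\lambda N)$-non-positive. Thus $K_X+\lambda N$ is pseudo-effective, and so $\lambda>1$. Put $s=\lambda/(1+\lambda)\in(\frac12,1)$. Then
\[
K_X+\lambda N=(1+\lambda)(K_X+sL).
\]
Let $(X',B'+M')$ be the transform of $(X,sB+sM)$. Take a common resolution $p\colon Y\to X$, $q\colon Y\to X'$ that contains $E$ and carries $M_Y$. We have
\[
p^*(K_X+sL)=q^*N'+G,\qquad G\geq 0.
\]
Hence $(X',B'+M')$ is $\epsilon$-lc, and it is an $\epsilon$-lc Fano fibration over $Z$ with $N'$ nef.

Each contracted ray is $K_X$-negative and $N$-positive, hence $L$-positive. By the Negativity Lemma, $q^*(B'+M')\geq s\,p^*L$. This gives the first inequality.

For the second one, write
\[
p^*N=q^*N'+(1-s)M_Y+G',\qquad G'=G+(1-s)(p^*L-M_Y).
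\]
By \eqref{eq.neg}, $G'$ is effective and $\mult_EG'=a(E,X',B'+M')-a(E,X,B+M)$. Now apply Lemma \ref{lem.tau}(1). \qed

\subsection{Proof of Proposition \ref{prop.fib}}
We write $L=B+M$, $L_Z=B_Z+M_Z$, and $a(E)=a(E,X,B+M)$. Let $K_X+L\sim_\bQ f^*N_Z$, and let $\theta=\theta(d,\epsilon)$ be as in Lemma \ref{lem.birkar}. If $E$ lies over $P$ with multiplicity $m$, then $0<a_Z(P)\leq a(E)/m$. So Lemma \ref{lem.tau}(4) gives
\begin{equation}\label{eq.base}
0<a(P,Z)\leq\frac{a(E)}{m}+\tau_P(L_Z).
\end{equation}
The proposition is the combination of Lemmas \ref{lem.first} and \ref{lem.second} below.

\begin{lem}\label{lem.first}
If $E$ is horizontal, then $2\theta\,\tau_E(L)\leq a(E)$. If $E$ lies over $P$ with multiplicity $m$, then $\theta\,\tau_E(L)\leq a(E,X)+m\,\tau_P(L_Z)$.
\end{lem}

\begin{proof}
Choose an ample divisor $A$ on $Z$ with $L+f^*A$ ample, and a rational number $0<\eta<1$. As $L+\eta f^*A=(1-\eta)L+\eta(L+f^*A)$, there is
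\[
0\leq\Gamma\sim_\bQ L+\eta f^*A\quad\text{with}\quad\mult_E\Gamma\geq(1-\eta)\tau_E(L).
\]
On the geometric generic fiber, $\Gamma$ is $\bQ$-linearly equivalent to the anticanonical divisor. If $E$ is horizontal, Lemma \ref{lem.birkar}(2) gives $2\theta\mult_E\Gamma\leq a(E)$, and we let $\eta\to 0$.

Suppose that $E$ lies over $P$. By the same lemma, $(X,(1-\theta)(B+M)+\theta\Gamma)$ is klt over the generic point of $Z$. Its log canonical divisor is $\bQ$-linearly equivalent to $f^*(N_Z+\theta\eta A)$. Its base pair $(Z,B'_Z+M'_Z)$ therefore satisfies $B'_Z+M'_Z=L_Z+\theta\eta A$ and
\[
m\,a(P,Z,B'_Z+M'_Z)\leq a(E,X)-\theta(1-\eta)\tau_E(L).
\]
By Lemma \ref{lem.tau}(4) and $a(P,Z)>0$, the left-hand side is at least $-m\,\tau_P(L_Z+\theta\eta A)$. Let $\eta\to 0$ and use Lemma \ref{lem.tau}(2).
\end{proof}

It remains to bound $a(E,X)$. We compare $E$ with a second divisor over $P$.

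\begin{lem}\label{lem.aux}
For every prime divisor $P$ over $Z$, there is a divisor $E_0$ over $X$, lying over $P$ with some multiplicity $m_0$, such that $a(E_0,X)\leq m_0\,a(P,Z)$.
\end{lem}

\begin{proof}
Take a resolution $Z'\to Z$ containing $P$, and a resolution $Y\to X$ mapping to $Z'$ on which the preimage of $P$ and the exceptional divisors form a simple normal crossing divisor. Let $A$ be a sufficiently ample divisor on $Z$, and let $l\Lambda$ be a general member of $|l(f^*A-K_X)|$, with $l$ large and divisible. Then $(X,\Lambda)$ is klt, and the pull-back of $\Lambda$ is transversal to this simple normal crossing divisor. So for $(X,\Lambda)$ the minimum in Theorem \ref{cbf} is attained at a component $E_0$ of the preimage of $P$, and $a(E_0,X,\Lambda)=a(E_0,X)$. This minimum is at most $a(P,Z)$, by Lemma \ref{lem.tau}(4) for the base pair of $(X,\Lambda)$.
\end{proof}

\begin{lem}\label{lem.second}
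There is $c_2=c_2(d,\epsilon)$ such that $a(E,X)\leq c_2\bigl(a(E)+m\,\tau_P(L_Z)\bigr)$ whenever $E$ lies over $P$ with multiplicity $m$.
\end{lem}

\begin{proof}
Take $E_0$ and $m_0$ from Lemma \ref{lem.aux}.

\medskip
\textbf{Step 1}. We choose a curve in a model of $Z$.

Let $Z_1\to Z$ be a resolution as in Theorem \ref{cbf} that contains $P$. By \eqref{eq.neg} and Lemma \ref{lem.tau}(1), $\tau_P(M_{Z_1})\leq\tau_P(L_Z)$. Adding a small ample $\bQ$-divisor to the nef divisor $M_{Z_1}$, we get an ample $\bQ$-divisor $H$ with $\tau_P(H)\leq\tau_P(L_Z)+a(E)/m$. Apply Lemma \ref{lem.curves} to $Z_1$, $P$, and $H$, and keep the name $P$ for the strict transform on $Z'$. The resulting curves $\gamma\subset Z'$ satisfy $P\cdot\gamma>0$ and
\begin{equation}\label{eq.gamma}
M_{Z'}\cdot\gamma\leq H\cdot\gamma\leq 2\,d!\left(\tau_P(L_Z)+\frac{a(E)}{m}\right)(P\cdot\gamma).
\end{equation}

Take a log resolution $Y\to X$ of $(X,B)$ that carries $M_Y$, contains $E$ and $E_0$, and has a morphism $\varphi\colon Y\to Z'$. Put
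\[
\Xi=B_Y-\varphi^*(B_{Z'}+M_{Z'}),\quad\text{so that}\quad K_{Y/Z'}+\Xi+M_Y\sim_\bQ 0.
\]
Let $\Sigma\subset Z'$ be a reduced divisor containing $P$ and the supports of $B_{Z'}$ and $M_{Z'}$, such that over $Z'\setminus\Sigma$ the map $\varphi$ is smooth and $B_Y$ has no vertical component. After blowing up $Y$ over $\Sigma$, we may choose for each component $Q\neq P$ of $\Sigma$ a divisor $D_Q\subset Y$ that attains the minimum $a_Z(Q)$.

Choose $k$ such that $-kK_X$ is Cartier and free over $Z$. Over an affine neighborhood of the generic point of the center of $P$ on $Z$, take a section of $-kK_X$ that vanishes identically on neither of the centers of $E$ and $E_0$. Multiply it by the $k$-th power of a rational top form on $Z'$ with neither zero nor pole along $P$. The result is a rational section $s$ of $-kK_{Y/Z'}$ with
\begin{equation}\label{eq.s}
\ord_E(s)=k\,(1-a(E,X)),\qquad\ord_{E_0}(s)=k\,(1-a(E_0,X)).
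\end{equation}

Now take $\gamma$ general with respect to all these choices. It is a smooth curve through a general point of $Z'$. It avoids any given subset of codimension two, and it meets $\Sigma$ transversally. By Bertini's theorem $Y_\gamma=\varphi^{-1}(\gamma)$ is smooth, and the finitely many prime divisors of $Y$ under consideration restrict to reduced divisors without common components. Moreover $K_{Y/Z'}|_{Y_\gamma}=K_{Y_\gamma/\gamma}$.

\medskip
\textbf{Step 2}. We pass to a semistable model.

By semistable reduction \cite[Theorem 7.17]{KM}, there are a finite cover $C\to\gamma$, of some degree $e$, and a resolution $W$ of $Y_\gamma\times_\gamma C$ whose fibers over $C$ are reduced. We may also require that the exceptional divisors of this resolution, the preimage of the support of $B_Y$, and the preimage of the exceptional locus of $Y\to X$ together form a simple normal crossing divisor. Let $\psi\colon W\to Y$ be the induced map. The natural identification of relative canonical bundles at the generic point defines a divisor $J$ with $\psi^*K_{Y/Z'}=K_{W/C}+J$. Put
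\[
B_W=J+\psi^*\Xi,\qquad M_W=\psi^*M_Y,
\]
and let $F$ be the base change of $X\to Z$ to the generic point of $C$. Since $\gamma$ passes through a general point, we are in the setting of Section \ref{setting}, and $s$ gives a nonzero element of $V_k$.

Let $D\subset Y$ be one of $E$, $E_0$, $D_Q$. It lies over a component $Q$ of $\Sigma$, with some multiplicity $m_D$. Let $p\in C$ lie over a point of $Q\cap\gamma$, with ramification index $e_p$. There is a component $D_p$ of $W_p$ that dominates a component of $D\cap Y_\gamma$. As $W_p$ is reduced, $W\to Y_\gamma$ has ramification index $e_p/m_D$ along $D_p$. The ramification formulas for $W\to Y_\gamma$ and $C\to\gamma$ give
\[
\mult_{D_p}J=(e_p-1)-\Bigl(\frac{e_p}{m_D}-1\Bigr)=e_p\Bigl(1-\frac{1}{m_D}\Bigr).
\]
Hence
\begin{align}
-b_{D_p}&=e_p\left(\frac{a(D)}{m_D}-a_Z(Q)+\mult_QM_{Z'}\right),\label{eq.b}\\
\frac{v_{D_p}(s)}{k}&=e_p\left(1-\frac{a(D,X)}{m_D}\right)\quad\text{for }D=E,E_0,\label{eq.v}
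\end{align}
where the second formula uses \eqref{eq.s}.

\medskip
\textbf{Step 3}. We apply the height inequality.

Define two selections $\bE$ and $\bE'$. At the points over $P$, take the components $D_p$ for $D=E$ and for $D=E_0$ respectively. At the points over a component $Q\neq P$ of $\Sigma$, let both be the component $D_p$ for $D=D_Q$. At all other points, let both be the strict transform of the smooth fiber of $\varphi$, whose coefficient in $B_W$ is zero.

The indices $e_p$ over a given point of $\gamma$ add up to $e$. Also $a_Z(P)>0$ and $a(E_0)\leq a(E_0,X)\leq m_0\,a(P,Z)$. So \eqref{eq.b} yields
\[
h(\bE)+h(\bE')\leq 2e\,(M_{Z'}\cdot\gamma)+e\,(P\cdot\gamma)\left(\frac{a(E)}{m}+a(P,Z)\right),
\]
while \eqref{eq.v} yields
\[
\sum_p\dist(E_p,E'_p)\geq e\,(P\cdot\gamma)\left(\frac{a(E,X)}{m}-a(P,Z)\right).
\]
Apply Theorem \ref{height}, divide by $e\,(P\cdot\gamma)$, and use \eqref{eq.gamma}. We find
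\[
\frac{a(E,X)}{m}\leq(c_0+1)\,a(P,Z)+c_0\,\frac{a(E)}{m}+4\,c_0\,d!\left(\tau_P(L_Z)+\frac{a(E)}{m}\right).
\]
Together with \eqref{eq.base}, this proves the lemma.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
There is nothing to prove in dimension zero. Assume that the theorem holds in dimensions less than $d$, for every $\epsilon$. The variety $X$ is klt by \eqref{eq.neg}. Passing to a small $\bQ$-factorialization \cite[Corollary 1.4.3]{BCHM}, we may assume that it is $\bQ$-factorial.

\medskip
\textbf{Step 1}. We reduce to the case where the pair is rational and $N$ is ample.

Let $\pi\colon Y\to X$ be a log resolution carrying $M_Y$, and let $A$ be ample on $X$. There is an effective exceptional $\bQ$-divisor $G$ such that $\pi^*A-G$ is ample. Replace $M_Y$ by the ample divisor $M_Y+\frac1j(\pi^*A-G)$. Then move its coefficients, and those of $B$, to sufficiently close rational numbers, keeping the supports.

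For $j\gg 0$ we obtain rational $\frac{\epsilon}{2}$-lc generalized pairs $(X,B_j+M_j)$ that converge to the given one, with $(B_j+M_j)-(B+M)$ ample. So $N_j=K_X+B_j+M_j$ is ample, and $\tau_E(B+M)\leq\tau_E(B_j+M_j)$. The log discrepancies of $E$ converge, and $\limsup\tau_E(N_j)\leq\tau_E(N)$. It therefore suffices to treat these pairs, with $\epsilon$ replaced by $\frac{\epsilon}{2}$.

\medskip
\textbf{Step 2}. We carry out the induction.

If $K_X+N=2N-(B+M)$ is pseudo-effective, then $\tau_E(B+M)\leq 2\tau_E(N)$ and we are done. Otherwise Proposition \ref{prop.mmp} applies. At the cost of a factor $2$, we may then assume that we have an $\epsilon$-lc Fano fibration $f\colon(X,B+M)\to Z$, where $Z$ is $\bQ$-factorial and $N\sim_\bQ f^*N_Z$ is nef.

If $E$ is horizontal, we conclude by Proposition \ref{prop.fib}(1). Suppose that $E$ lies over $P$ with multiplicity $m$. The base pair is $\delta$-lc by Lemma \ref{lem.birkar}(1), and $K_Z+B_Z+M_Z=N_Z$ is nef. By induction,
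\[
\tau_P(B_Z+M_Z)\leq c(\dim Z,\delta)\bigl(a_Z(P)+\tau_P(N_Z)\bigr).
\]
Now $m\,a_Z(P)\leq a(E,X,B+M)$, and $m\,\tau_P(N_Z)\leq\tau_E(N)$ by Lemma \ref{lem.tau}(3). Hence Proposition \ref{prop.fib}(2) gives
\[
\tau_E(B+M)\leq c_1\bigl(1+c(\dim Z,\delta)\bigr)\bigl(a(E,X,B+M)+\tau_E(N)\bigr).
\]
As $\delta$ depends only on $d$ and $\epsilon$, the theorem follows. \qed

\section{Varieties of Calabi--Yau type}

\begin{proof}[Proof of Corollary \ref{cor.cy}]
Regard $M=-(K_X+B)$ as a nef part on $X$ itself. Then $(X,B+M)$ has the same log discrepancies as $(X,B)$, and $N=0$. Theorem \ref{main} gives
\[
\mult_E\Gamma\leq\tau_E(-K_X)\leq c\,a(E,X,B)
\]
for every $E$. With $t=1/(2c)$, we get $a(E,X,B+t\Gamma)\geq\frac12a(E,X,B)\geq\frac{\epsilon}{2}$. The choice $\Gamma=B$ is allowed because $-K_X-B$ is nef.
\end{proof}

\begin{cor}\label{cor.rays}
Let $(X,B)$ and $t$ be as in Corollary \ref{cor.cy}.
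\begin{enumerate}
\item Every extremal ray of $\overline{NE}(X)$ on which $K_X$ is positive is spanned by a rational curve $\ell$ with $K_X\cdot\ell\leq 2d/t$.
\item Let $f\colon X\to Z$ be a contraction with $-K_X$ ample over $Z$, and let $H$ be an ample Cartier divisor on $Z$. Then $-K_X+nf^*H$ is ample for every $n>2d/t$.
\end{enumerate}
\end{cor}

\begin{proof}
Put $D=K_X+(1+t)B=(1+t)(K_X+B)-tK_X$. Then $tK_X\cdot z\leq-D\cdot z$ for all $z\in\overline{NE}(X)$. The pair $(X,(1+t)B)$ is klt. By the Cone Theorem with Kawamata's bound on lengths \cite{Ka}, \cite[Theorem 3.7]{KM}, the cone $\overline{NE}(X)$ is generated by its $D$-non-negative part and by rational curves $\ell_i$ with $0<-D\cdot\ell_i\leq 2d$. The divisor $K_X$ is non-positive on the first part, and $K_X\cdot\ell_i\leq 2d/t$. This proves (1).

In (2), each $\ell_i$ either is contracted by $f$, so that $K_X\cdot\ell_i<0$, or satisfies $f^*H\cdot\ell_i\geq 1$. Hence $-K_X+\frac{2d}{t}f^*H$ is nef. Since $-K_X+n'f^*H$ is ample for $n'\gg 0$, the claim follows by convexity.
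\end{proof}

We finish with an example showing that these statements are global in nature.

\begin{example}\label{example}
Let $X=\bP^1\times\bP^1$, with affine coordinates $x,y$. For $j\geq 2$, let $B$ be one half of the closure of the curve $x^2=y^{2j}$, and let $M$ be a line $\{x=\text{const}\}$, regarded as a nef part on $X$. Then $(X,B+M)$ is $\frac12$-lc, and $N$ is numerically $j-2$ times a line $\{y=\text{const}\}$. The monomial divisor $E$ with $\ord_Ex=j$ and $\ord_Ey=1$ has
\[
a(E,X,B+M)=1,\qquad\mult_EB=j,\qquad\tau_E(N)=j-2.
\]
So the term $\tau_E(N)$ in Theorem \ref{main} is necessary and has the right order of growth. Moreover $(X,(1+\frac1j)B)$ is not klt at the origin, although $K_X+B$ is $\bQ$-linearly trivial near that point. Thus Conjecture \ref{conj} has no analogue for germs.
\end{example}

\end{document}
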